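\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\mf}{\mathfrak m}
\newcommand{\If}{\mathfrak I}
\newcommand{\xb}{\mathbf x}
\newcommand{\yb}{\mathbf y}
\newcommand{\zb}{\mathbf z}
\newcommand{\Lb}{\mathbf L}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\exc}{exc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{notation}[theorem]{Notation}
\newtheorem*{mainthm}{Main Theorem}

\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Matrix Choosability and Frobenius Powers}
\author{Claude}
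\date{Autonomous unpublished manuscript}

\begin{abstract}
DeVos conjectured that every invertible matrix over $\F_p$ is $(a,b)$-choosable whenever the interval $[p+1-b,\,a-1]$ is nonempty. We prove this, for matrices of every size, whenever the interval contains $p/k$ for some integer $k$. In particular, the conjectured list sizes are correct to within one for all $a\leq \sqrt p+1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, let $M$ be an invertible $n\times n$ matrix over $\F_p$, and let $1\leq a,b\leq p$. The matrix $M$ is \emph{$(a,b)$-choosable} if, for all sets $S_1,\dots,S_n\subseteq\F_p$ of size $a$ and $T_1,\dots,T_n\subseteq \F_p$ of size $b$, there is a vector $z$ with
\[
z\in S_1\times\dots\times S_n\qquad\text{and}\qquad Mz\in T_1\times\dots\times T_n.
\]
This notion goes back to DeVos \cite{DeVos}. His choosability conjecture, stated in \cite[\S1.3]{NPT}, predicts that $M$ is $(j+2,p-j)$-choosable for every $j$. In other words, $a+b\geq p+2$ should suffice, however large $n$ may be. The much weaker assertion that $M$ is $(p-1,p-1)$-choosable for $p\geq5$ is the Alon--Jaeger--Tarsi conjecture \cite{AT}.

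The Combinatorial Nullstellensatz reduces choosability to an ideal membership problem of the kind measured by $F$-thresholds: which powers of the product of the rows of $M$ lie in a monomial parameter ideal? We give a bound that does not depend on the number of variables.

\begin{mainthm}
Let $K$ be a field of characteristic $p>0$ and let $L_1,\dots,L_n$ be linearly independent linear forms in $K[z_1,\dots,z_n]$. Let $m,c\geq 0$ and $k\geq1$ be integers with $m+1\leq p/k\leq c$. Then
\[
(L_1\cdots L_n)^m\notin (z_1^{c+1},\dots,z_n^{c+1}).
\]
Consequently, every invertible matrix over $\F_p$ is $(a,b)$-choosable provided that
\[
p+1-b\leq \frac pk\leq a-1\quad\text{for some positive integer }k.
\]
\end{mainthm}

A version for weighted vector configurations is stated and proved in Section \ref{sec:proof}. We deduce in Corollary \ref{cor:ranges} that every invertible matrix over $\F_p$ is
\[
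(j+3,\,p-j)\text{-choosable}\quad\text{for all $j\geq1$ with }(j+1)(j+2)\leq p.
\]
More generally, $a+b\geq p+2+(a-1)^2/p$ suffices for $a\geq 2$, and so does $a+b\geq 7p/6+2$. We do not prove the conjecture itself. For $1<k<p$ the number $p/k$ is not an integer, so our hypothesis then forces $a+b\geq p+3$, one more than DeVos predicts.

Earlier results concern lists which omit few elements of $\F_p$ on both sides. Nagy and Pach \cite{NP} proved the Alon--Jaeger--Tarsi conjecture for $p>61$, $p\neq79$, and proved $(p-j,p-j)$-choosability when $p$ is large in terms of $j$; see also \cite{NPT}. Our theorem contains the Alon--Jaeger--Tarsi conjecture for all $p\geq 5$, by taking $k=2$. Keevash \cite{Keevash} recently proved the additive basis conjecture by an induction over subspaces. His list version \cite[Corollary 1.5]{Keevash} applies to $t$ bases and lists of size $\ell$ when $t(\ell-1)\geq2(p-1)$. For the two bases considered here, that condition forces $\ell=p$.

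In characteristic zero, Wu and Yang \cite[Theorem 1.2]{WY} obtain the sharp statement, with $c=m+1$; they also report an independent proof by Davis. For $m=1$ this is the permanent conjecture of Kahn and Tarsi. In odd characteristic, the sharp statement is the case of equal blocks in a conjecture of Alon, Linial and Meshulam \cite{ALM}, as formulated in \cite[Conjecture 6.1]{WY}. Our theorem gives $c=m+2$ in every characteristic $p\geq(m+1)(m+2)$. Like Wu and Yang, we modify a distinguished differential form by an exact form. Their argument divides by integers which grow with $n$, so it is not available when $p$ is fixed. We replace these divisions with a bound on the degrees in which the resulting obstructions can occur.

The main theorem also bounds $F$-pure thresholds. For $k\geq2$, the polynomial $(z_1\cdots z_n)^{k-1}L_1\cdots L_n$ has $F$-pure threshold within $2/p$ of the degree bound $1/k$, for every $n$ and every choice of the $L_i$ (Corollary \ref{cor:fpt}).

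\begin{notation}
Throughout, $K$ is a field of characteristic $p>0$, and $V$ is a finite-dimensional $K$-vector space. We write $\mf^{[p]}$ for the ideal of $\Sym V$ generated by the $p$th powers of the elements of $V$. It is generated by the $p$th powers of any basis.
\end{notation}

\section{Preliminaries}

We work in the polynomial de Rham complex $\Omega(V)=\Sym V\otimes\bigwedge dV$. Besides its cohomological degree, it has a \emph{weight}, for which $v$ and $dv$ both have weight one when $v\in V$. The differential preserves weight. A subscript indicates a weight component, and all forms are taken to be homogeneous for the weight.

\subsection{Background on Polynomial Differential Forms}

\begin{defn}
For a subspace $F\subseteq V$, let $\If_F$ be the ideal of $\Omega(V)$ generated by $F$ and $dF$. We abbreviate $\If_{Kv}$ to $\If_v$. For $0\neq\omega\in\Omega(V)_D$, set
\[
\ord_F\omega=\max\{j:\omega\in\If_F^j\},\qquad \deg_F\omega=D-\ord_F\omega.
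\]
We put $\ord_F0=\infty$ and $\deg_F0=-\infty$.
\end{defn}

Call a basis of $V$ \emph{adapted} to $F$ if it contains a basis of $F$. Expand $\omega$ in monomials in an adapted basis and its differentials. Then $\ord_F\omega$ is the least number of factors from $F$ or $dF$ in a monomial of $\omega$, and $\deg_F\omega$ is the greatest number of other factors.

\begin{prop}\label{prop:basic}
Let $G\subseteq F\subseteq V$ be subspaces.
\begin{enumerate}
\item We have $\deg_F(\omega\eta)\leq\deg_F\omega+\deg_F\eta$ and $\deg_Fd\omega\leq\deg_F\omega$.
\item We have $\ord_F\omega\geq\ord_G\omega$ and $\deg_F\omega\leq\deg_G\omega$. If $\omega\in\Omega(F)$, then $\deg_G\omega$ is the same in $\Omega(F)$ as in $\Omega(V)$.
\item If $0\neq v\in V$, then $\ord_F(v\omega)=\ord_Fv+\ord_F\omega$, and likewise for $\deg_F$.
\item For $D\geq0$ there is a canonical isomorphism of complexes
\[
\frac{\{\deg_F\leq D\}}{\{\deg_F<D\}}\cong\Omega(F)\otimes\Omega(V/F)_D.
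\]
\end{enumerate}
\end{prop}

\begin{proof}
Claims (1)--(3) are read off in an adapted basis, which in (3) we choose to contain $v$. For (4), a complement $V'$ of $F$ gives $\Omega(V)=\Omega(F)\otimes\Omega(V')$, and we project onto $\Omega(F)\otimes\Omega(V')_D$. The inverse sends $\phi\otimes\psi$ to the class of $\phi\tilde\psi$, where $\tilde\psi\in\Omega(V)_D$ lifts $\psi$. Two lifts differ by an element of $\If_F$, so the inverse does not depend on $V'$.
\end{proof}

We call the image of $\omega$ under (4) its \emph{symbol}. In any basis adapted to $F$, it is the sum of those terms of $\omega$ with $\deg_F=D$.

\begin{lemma}\label{lemma:euler}
A product of ideals of the form $\If_v$ is a subcomplex of $\Omega(V)$, and it is exact in every weight not divisible by $p$.
\end{lemma}

\begin{proof}
Let $\iota$ be contraction with the Euler vector field, so that $\iota(dv)=v$ and $\iota(v)=0$. The odd derivations $d$ and $\iota$ preserve each $\If_v$, hence any product of these ideals. In weight $D$, the operator $d\iota+\iota d$ is multiplication by $D$.
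\end{proof}

\begin{lemma}\label{lemma:cartier}
Let $x_1,\dots,x_s\in V$ be linearly independent and let $J=\If_{x_1}\cap\dots\cap\If_{x_s}$, with $J=\Omega(V)$ if $s=0$. If $H^j(J)_{pu}\neq0$, then $u\geq s$ and $u\geq j$.
\end{lemma}

\begin{proof}
Extend to a basis $x_1,\dots,x_r$. Then $J$ is the tensor product of the positive-weight parts of $\Omega(Kx_i)$ for $i\leq s$ with the complexes $\Omega(Kx_i)$ for $i>s$. The cohomology of $\Omega(Kx)$ has a basis consisting of $1$ and the forms $x^{pl}$, $x^{pl-1}dx$ with $l\geq1$. By the K\"unneth formula, products of these give a basis for the cohomology of $J$. In such a product, each of the first $s$ factors has weight at least $p$, and so does each factor of cohomological degree one.
\end{proof}

\subsection{Products of Linear Forms, after Conca--Herzog and Ardila--Postnikov}

Fix nonzero vectors $\ell_1,\dots,\ell_N\in V$, with repetitions allowed. For a subspace $G$, let $N(G)$ be the number of indices $i$ with $\ell_i\in G$. By Proposition \ref{prop:basic} (2), it suffices to check the inequalities in the next two lemmas when $G$ is spanned by some of the $\ell_i$.

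The first lemma is an analog for differential forms of Conca and Herzog's description of products of linear ideals \cite{CH}. The second is a standard fact about external zonotopal spaces; see \cite{AP,HR}. We include proofs valid over any field. Related spaces of forms are studied in \cite{CL,RTW}.

\begin{lemma}\label{lemma:product}
A form $\psi$ lies in $\If_{\ell_1}\cdots\If_{\ell_N}$ if and only if $\ord_G\psi\geq N(G)$ for every subspace $G$.
\end{lemma}

\begin{proof}
Elements of the product satisfy the inequalities. We prove the converse by induction on $N$, the case $N=0$ being trivial. Put $\ell=\ell_N$ and choose a complement $V'$ of $K\ell$, which we identify with $V/K\ell$. Since $\psi\in\If_\ell$, we may write
\[
\psi=d\ell\wedge\alpha+\ell\beta,\qquad\alpha\in\Omega(V').
\]
We first reduce to the case $\alpha=0$. If some other $\ell_i$ is proportional to $\ell$, then $\ord_{K\ell}\psi\geq2$, so $\alpha=0$ already.

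Otherwise the images $\bar\ell_1,\dots,\bar\ell_{N-1}$ in $V/K\ell$ are nonzero. Let $G$ be a subspace containing $\ell$, and use a basis consisting of $\ell$ and a basis of $V'$ adapted to $G\cap V'$. Each monomial of $d\ell\wedge\alpha$ occurs in $\psi$, so $\ord_{G/K\ell}\alpha\geq N(G)-1$. By induction, $\alpha\in\If_{\bar\ell_1}\cdots\If_{\bar\ell_{N-1}}$. Lift it to a form $\tilde\alpha\in\If_{\ell_1}\cdots\If_{\ell_{N-1}}$ of the same weight. We have $\alpha-\tilde\alpha\in\If_\ell$ and $d\ell\wedge\If_\ell\subseteq\ell\,\Omega(V)$. Subtracting the element $d\ell\wedge\tilde\alpha$ of the product therefore makes $\psi$ divisible by $\ell$.

Now $\psi=\ell\beta$. By Proposition \ref{prop:basic} (3), the form $\beta$ satisfies the inequalities for $\ell_1,\dots,\ell_{N-1}$, and induction applies.
\end{proof}

\begin{lemma}\label{lemma:span}
Let $g\in\Sym V$ be homogeneous, with $\deg_Gg\leq N-N(G)$ for every subspace $G$. Then $g$ is a linear combination of products $\prod_{i\in I}\ell_i$ with $I\subseteq\{1,\dots,N\}$.
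\end{lemma}

\begin{proof}
Each such product satisfies the inequalities. If $N=0$, then taking $G=0$ shows that $g$ is constant. If $N>0$, the image of $g$ in $\Sym(V/K\ell_N)$ satisfies the inequalities for the list of nonzero images of the $\ell_i$. By induction, we may subtract a combination of products of the same degree as $g$ and assume $g=\ell_Nh$. By Proposition \ref{prop:basic} (3), the polynomial $h$ satisfies the inequalities for $\ell_1,\dots,\ell_{N-1}$, and induction applies again.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

Let $(v_e)_{e\in E}$ be a finite family of nonzero vectors in $V$, where $\dim V=n$, and let $X\subseteq E$ index a basis of $V$. A \emph{flat} is a subspace spanned by some of the $v_e$; this includes $0$ and $V$. For a flat $F$ and integers $(w_e)_{e\in E}$, write
\[
w(F)=\sum_{v_e\in F}w_e,\qquad s(F)=\#\{e\in X:v_e\in F\}.
\]
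The main theorem will follow from this statement.

\begin{theorem}\label{thm:general}
Let $k$ be a positive integer and let $(w_e)_{e\in E}$ be nonnegative integers such that $w(V)=kn$ and
\begin{equation}\label{eqn:hypothesis}
w(F)\leq\dim F+(k-1)s(F)\quad\text{for every flat }F.
\end{equation}
Let $(c_e)_{e\in E}$ be integers with $c_e>pw_e/k$. Then there are integers $0\leq\gamma_e\leq c_e$ such that
\[
\sum_{e\in E}\gamma_e=(p-1)n\qquad\text{and}\qquad\prod_{e\in E}v_e^{\gamma_e}\notin\mf^{[p]}.
\]
\end{theorem}

Write $x_1,\dots,x_n$ for the basis indexed by $X$. We aim to represent the de Rham class of $(x_1\cdots x_n)^{p-1}dx_1\wedge\dots\wedge dx_n$ by a form to which Lemma \ref{lemma:span} applies. As in Hara's work on the Cartier operator \cite{Hara}, we use the whole de Rham complex to control its top cohomology.

The obstruction lies in a quotient complex, which we filter by flats. Each graded piece is the tensor product of a complex on a smaller flat with a complex that is exact in weights prime to $p$. Passing to a smaller flat moves the obstruction at most one step further from the top cohomological degree. It also raises the integer $w(F)-ku$ by at least one, where $pu$ is the weight of the obstruction. Condition \eqref{eqn:hypothesis} shows that the cohomology in Lemma \ref{lemma:cartier} is too far from the top degree to be reached in this way. There are four steps.
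\begin{enumerate}
\item We construct the filtration and compute its graded pieces.
\item We bound the degrees in which cohomology occurs.
\item We prove Theorem \ref{thm:general}.
\item We deduce the main theorem and its corollaries.
\end{enumerate}
In Steps (1)--(3) we keep the hypotheses of Theorem \ref{thm:general}. In particular, $c_e\geq1$ for all $e$. We define $c(F)$ in the same way as $w(F)$.

\subsection{Step (1)}

\begin{defn}
Let $F$ be a flat. Let $J(F)\subseteq\Omega(F)$ be the intersection of the ideals $\If_{x_i}$ with $x_i\in F$. For a flat $G\subseteq F$ and a form $\omega\in\Omega(F)$, set
\[
\exc_G\omega=\deg_G\omega-\bigl(c(F)-c(G)\bigr).
\]
Let $A(F)\subseteq J(F)$ be spanned by the forms of $J(F)$ with $\exc_G\omega<0$ for every flat $G\subsetneq F$. Finally, for a flat $G\subsetneq F$, put
\[
T(F/G)=\prod_{v_e\in F\setminus G}\If_{\bar v_e}^{\,c_e}\subseteq\Omega(F/G),
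\]
where $\bar v_e$ is the image of $v_e$ in $F/G$.
\end{defn}

All three spaces are complexes, and $A(0)=J(0)=K$. The next lemma is a counterpart for forms of the decomposition by flats that occurs in partial fractions; compare \cite{DP}.

\begin{lemma}\label{lemma:filtration}
For every flat $F$, the complex $J(F)/A(F)$ has a filtration, finite in each weight, whose graded pieces are the complexes
\[
A(G)\otimes T(F/G)_D,\qquad G\subsetneq F\text{ a flat},\quad D\geq c(F)-c(G).
\]
\end{lemma}

\begin{proof}
We may assume $F\neq0$. List the flats properly contained in $F$ as $G_1,\dots,G_q$, in order of weakly decreasing dimension. For $\sigma\geq0$ and $0\leq i\leq q$, let $\Fil_{\sigma,i}\subseteq J(F)$ be the subcomplex defined by
\[
\exc_{G_l}\omega\leq\sigma\ \text{ for }l\leq i,\qquad\exc_{G_l}\omega<\sigma\ \text{ for }l>i.
\]
Then $\Fil_{0,0}=A(F)$ and $\Fil_{\sigma,q}=\Fil_{\sigma+1,0}$. In each weight, this chain reaches $J(F)$ after finitely many steps.

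Fix $\sigma\geq 0$ and $i\geq1$. Put $G=G_i$ and $D=c(F)-c(G)+\sigma$. The symbol along $G$ gives an injection of complexes
\[
\Fil_{\sigma,i}/\Fil_{\sigma,i-1}\longrightarrow\Omega(G)\otimes\Omega(F/G)_D.
\]
We show that its image is $A(G)\otimes T(F/G)_D$.

Let $\omega\in\Fil_{\sigma,i}$. For a flat $H\subseteq F$ comparable with $G$, compute the symbol in a basis adapted to both $G$ and $H$. Let $\phi\otimes\psi$ be one of its monomials.
\begin{itemize}
\item If $H=Kx_j\subseteq G$, then $\omega\in\If_{x_j}$, so $\phi\in\If_{x_j}$.
\item If $H\subsetneq G$, then $H$ comes after $G$ in the list. Hence $\deg_H\phi+D<c(F)-c(H)+\sigma$, that is, $\deg_H\phi<c(G)-c(H)$.
\item If $G\subseteq H\subseteq F$, then $\deg_{H/G}\psi\leq c(F)-c(H)+\sigma$; for $H=F$ this holds because $\sigma\geq0$. Hence $\ord_{H/G}\psi\geq c(H)-c(G)$.
\end{itemize}
Each conclusion confines one tensor factor to a subspace which does not depend on the basis. Taken over all $H$, the first two put the symbol in $A(G)\otimes\Omega(F/G)_D$. The subspaces $H/G$ in the third are exactly those spanned by some of the $\bar v_e$. Applying Lemma \ref{lemma:product} to the list with $c_e$ copies of each $\bar v_e$, we find that the symbol lies in $\Omega(G)\otimes T(F/G)_D$. It therefore lies in $A(G)\otimes T(F/G)_D$.

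Conversely, $T(F/G)_D$ is spanned by products $\psi$ with $c_e$ factors from $\{\bar v_e,d\bar v_e\}$ for each $v_e\in F\setminus G$, and with $\sigma$ further factors of weight one. Lift such a product to $\tilde\psi\in\Omega(F)$ by removing the bars and lifting the last $\sigma$ factors arbitrarily. Let $\phi\in A(G)$. Then $\phi\tilde\psi\in J(F)$: we have $\phi\in\If_{x_j}$ if $x_j\in G$, and $\tilde\psi\in\If_{x_j}$ if $x_j\in F\setminus G$, because every $c_e$ is positive.

Let $H\subsetneq F$ be a flat, and let $H'$ be spanned by the $v_e$ lying in $G\cap H$. Counting factors gives
\[
\deg_H\tilde\psi\leq\sigma+\sum_{v_e\in F\setminus(G\cup H)}c_e=\sigma+c(F)-c(G)-c(H)+c(H').
\]
We also have
\[
\deg_H\phi\leq\deg_{H'}\phi\leq c(G)-c(H'),
\]
and the last inequality is strict unless $H'=G$. Adding, we obtain $\exc_H(\phi\tilde\psi)\leq\sigma$, with strict inequality unless $H\supseteq G$. Every proper flat of $F$ containing $G$ is among $G_1,\dots,G_i$. Thus $\phi\tilde\psi\in\Fil_{\sigma,i}$, and its symbol is $\phi\otimes\psi$.
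\end{proof}

\subsection{Step (2)}

\begin{lemma}\label{lemma:vanishing}
Let $F$ be a flat and let $j,u$ be integers.
\begin{enumerate}
\item If $H^j(J(F)/A(F))_{pu}\neq0$, then $\dim F-j\geq w(F)-ku+1$.
\item If $H^j(A(F))_{pu}\neq0$, then $\dim F-j\geq w(F)-ku$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on $\dim F$. Claim (1) is vacuous for $F=0$.

Suppose $H^j(J(F)/A(F))_{pu}\neq0$. Then some graded piece in Lemma \ref{lemma:filtration} has nonzero $H^j$ in weight $pu$. By the K\"unneth formula, there are a flat $G\subsetneq F$ and integers $j'$ and $D\geq c(F)-c(G)$ such that
\[
H^{j'}(A(G))_{pu-D}\neq0\qquad\text{and}\qquad H^{j-j'}(T(F/G))_D\neq0.
\]
The second condition gives $j-j'\leq\dim F-\dim G$. By Lemma \ref{lemma:euler}, it also gives $D=p(u-u')$ for some integer $u'$. At least one $v_e$ lies in $F\setminus G$, so
\[
k(u-u')\geq\frac kp\bigl(c(F)-c(G)\bigr)>w(F)-w(G).
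\]
The two ends of this inequality are integers. Hence
\[
w(G)-ku'\geq w(F)-ku+1.
\]
Applying (2) to $G$, we conclude that
\[
\dim F-j\geq\dim G-j'\geq w(G)-ku'\geq w(F)-ku+1.
\]

Now suppose $H^j(A(F))_{pu}\neq0$. By the long exact sequence, either $H^{j-1}(J(F)/A(F))_{pu}\neq0$ or $H^j(J(F))_{pu}\neq0$. In the first case, (1) gives the required inequality. In the second, Lemma \ref{lemma:cartier} gives $u\geq s(F)$ and $u\geq j$. By \eqref{eqn:hypothesis},
\[
w(F)-ku\leq\dim F+(k-1)s(F)-ku\leq\dim F-u\leq\dim F-j.\qedhere
\]
\end{proof}

\subsection{Step (3)}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Apply Lemma \ref{lemma:vanishing} (1) with $F=V$ and $j=u=n$. Since $w(V)=kn$, its conclusion would read $0\geq1$. Therefore
\[
H^n(J(V)/A(V))_{pn}=0.
\]
Put $d\xb=dx_1\wedge\dots\wedge dx_n$. The closed form $(x_1\cdots x_n)^{p-1}d\xb$ lies in $J(V)_{pn}$, so we can write
\[
(x_1\cdots x_n)^{p-1}d\xb=g\,d\xb+d\eta,\qquad g\,d\xb\in A(V)_{pn}.
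\]
A derivative with respect to $x_i$ has no monomial in which the exponent of $x_i$ is $p-1$. Hence $(x_1\cdots x_n)^{p-1}$ has coefficient $1$ in $g$, and $g\notin\mf^{[p]}$.

The form $d\xb$ is a nonzero multiple of the volume form of any other basis. For every flat $G\subsetneq V$, we thus have
\[
\deg_Gg\leq\deg_G(g\,d\xb)<c(V)-c(G),
\]
while $\deg_Vg=0$. Apply Lemma \ref{lemma:span} to the list with $c_e$ copies of each $v_e$. It expresses $g$ as a linear combination of products $\prod v_e^{\gamma_e}$ of degree $(p-1)n$ with $0\leq \gamma_e\leq c_e$. At least one of these products lies outside $\mf^{[p]}$.
\end{proof}

\subsection{Step (4)}

We pass from ideal membership to choosability as in \cite{AT}, using the Combinatorial Nullstellensatz.

\begin{lemma}[\cite{Alon}, Theorem 1.2]\label{lemma:CN}
Let $P\in K[z_1,\dots,z_n]$ have a monomial $z_1^{\alpha_1}\cdots z_n^{\alpha_n}$ of degree $\deg P$ with nonzero coefficient. If $S_j\subseteq K$ and $|S_j|>\alpha_j$ for all $j$, then $P$ is nonzero at some point of $S_1\times\dots\times S_n$.
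\end{lemma}

\begin{proof}[Proof of the Main Theorem]
If $k=p$, then $m=0$ and the first assertion is trivial. If $k=1$, then $m<p\leq c$. In this case $(L_1\cdots L_n)^m$ lies outside $(L_1^p,\dots,L_n^p)=(z_1^p,\dots,z_n^p)$, which suffices. For all other $k$, the number $p/k$ is not an integer, so
\[
m+1<p/k<c.
\]

Write $L_i=\sum_jM_{ij}z_j$. Let $V$ have basis $x_1,\dots,x_n$, and put $y_j=\sum_iM_{ij}x_i$. We apply Theorem \ref{thm:general} to the family $x_1,\dots,x_n,y_1,\dots,y_n$, with
\[
(w_e,c_e)=\begin{cases}(k-1,\ p-1-m)&\text{for the vectors }x_i,\\(1,\ c)&\text{for the vectors }y_j.\end{cases}
\]
We have $w(V)=kn$ and $c_e>pw_e/k$. Condition \eqref{eqn:hypothesis} holds because the $y_j$ are linearly independent.

We obtain a product $\xb^\beta\yb^\alpha\notin\mf^{[p]}$ of degree $(p-1)n$, with $\beta_i\leq p-1-m$ and $\alpha_j\leq c$. Set $\mu_i=p-1-\beta_i$, so that $m\leq\mu_i\leq p-1$. The only monomial in the $x_i$ of degree $(p-1)n$ outside $\mf^{[p]}$ is $(x_1\cdots x_n)^{p-1}$. Hence the coefficient $[\xb^\mu]\,\yb^\alpha$ is nonzero. Now
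\[
\Bigl(\prod_i\mu_i!\Bigr)[\xb^\mu]\,\yb^\alpha=\Bigl(\prod_j\alpha_j!\Bigr)[\zb^\alpha]\,\Lb^\mu,
\]
since both sides equal the permanent of the matrix obtained from $M$ by taking $\mu_i$ copies of row $i$ and $\alpha_j$ copies of column $j$. The left side is nonzero in $K$. Thus $\zb^\alpha$ occurs in $\Lb^\mu$, and $\Lb^\mu\notin(z_1^{c+1},\dots,z_n^{c+1})$. The same holds for its divisor $(L_1\cdots L_n)^m$. This proves the first assertion.

For the second, let $K=\F_p$, and let $S_j$ and $T_i$ be lists of sizes $a$ and $b$. Take $m=p-b$ and $c=a-1$. The polynomial
\[
P=\prod_{i=1}^n\ \prod_{t\in\F_p\setminus T_i}(L_i-t)
\]
has top-degree part $(L_1\cdots L_n)^m$. By the first assertion, this part contains a monomial whose exponents are all less than $a$. Lemma \ref{lemma:CN} gives $z\in S_1\times\dots\times S_n$ with $P(z)\neq0$, which means that $Mz\in T_1\times\dots\times T_n$.
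\end{proof}

\begin{cor}\label{cor:ranges}
Let $2\leq a,b\leq p$. Every invertible matrix over $\F_p$ is $(a,b)$-choosable in each of the following cases.
\begin{enumerate}
\item $a+b\geq p+2+\dfrac{(a-1)^2}{p+a-1}$.
\item $a+b\geq p+3$ and $(a-1)(a-2)\leq p$.
\item $a+b\geq p+3$ and $a=\lceil p/k\rceil+1$ for some positive integer $k$.
\item $a+b\geq 7p/6+2$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $k=\lceil p/(a-1)\rceil$. Then
\[
a-1\geq\frac pk>\frac{p(a-1)}{p+a-1}=a-1-\frac{(a-1)^2}{p+a-1}\geq p+1-b.
\]
In case (2) we have $(a-1)^2\leq p+a-1$, so (1) applies. In case (3) we have $p+1-b\leq a-2<p/k\leq a-1$.

For (4), replacing the matrix by its inverse lets us assume $a\leq b$. The interval $[p+1-b,a-1]$ has length at least $p/6$, and its left endpoint lies in $[1,p/2]$. Consecutive terms of the sequence $p/2,p/3,p/4,\dots$ differ by at most $p/6$, so the interval contains one of them.
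\end{proof}

Recall that the $F$-pure threshold of $f\in (z_1,\dots,z_n)$ at the origin is the supremum $\fpt(f)$ of the numbers $t/p^e$ with $f^t\notin(z_1^{p^e},\dots,z_n^{p^e})$; see \cite{MTW}.

\begin{cor}\label{cor:fpt}
Let $L_1,\dots,L_n$ be linearly independent linear forms in $K[z_1,\dots,z_n]$, let $k\geq2$, and let $f=(z_1\cdots z_n)^{k-1}L_1\cdots L_n$. Then
\[
\frac1k-\frac2p<\fpt(f)\leq\frac1k.
\]
\end{cor}

\begin{proof}
The upper bound holds because $f$ is homogeneous of degree $kn$. The lower bound is trivial for $k>p$. Otherwise, put $m=\lfloor p/k\rfloor-1$ and $c=\lceil p/k\rceil$. The integer $(k-1)m$ is at most $p-p/k-1$, hence at most $p-c-1$. By the main theorem, $(L_1\cdots L_n)^m$ has a monomial with all exponents at most $c$. So $f^m$ has a monomial with all exponents less than $p$, and $\fpt(f)\geq m/p>1/k-2/p$.
\end{proof}

We close with a parity example which limits any further improvement.

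\begin{example}
Let $p$ be odd, let $a$ be even with $2\leq a<p$, and let
\[
M=\begin{pmatrix}1&1\\1&-1\end{pmatrix},\qquad S_1=S_2=\{0,1,\dots,a-1\}.
\]
Let $T_1$ omit the residues of the $a-1$ odd integers in $[1,2a-3]$. Let $T_2$ omit the residues of the $a-1$ even integers in $[2-a,a-2]$. For integers $z_1,z_2\in[0,a-1]$, either $z_1+z_2$ is odd or $z_1-z_2$ is even. Hence $M$ is not $(a,p+1-a)$-choosable.

Suppose in addition that $a\geq4$ and $(a-1)(a-2)\leq p$. By Corollary \ref{cor:ranges}, the least $b$ for which all invertible matrices over $\F_p$ are $(a,b)$-choosable is either $p+2-a$ or $p+3-a$. DeVos's conjecture predicts the first value.
\end{example}

\end{document}
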